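\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\uu}{\mathbf u}
\newcommand{\zz}{\mathbf z}
\newcommand{\ff}{\mathbf f}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Nonlinear Wave Observations at a Single Event]{Determining Lorentzian Manifolds From Nonlinear Wave Observations at a Single Event}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a semilinear wave equation on a globally hyperbolic manifold of any dimension, whose nonlinearity is a polynomial with nonvanishing leading coefficient. We place sources in an arbitrary open set and record the solution at one point of space-time. We prove that these data determine the manifold and the equation, up to gauge, in the whole causal diamond between the sources and that point.
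\end{abstract}

\maketitle

\section{Introduction}

Kurylev, Lassas and Uhlmann \cite{KLU} discovered that the interaction of nonlinear waves reveals the conformal structure of a four-dimensional space-time, when sources and receivers fill a tube around a timelike curve. Their method of higher order linearization has since been used to recover the conformal factor, the nonlinearity and lower order terms \cite{LUW,CLOP,FO,LLPT,CLZ}. Feizmohammadi, Lassas and Oksanen \cite{FLO} treated the nonlinearity $u^m$, $m\geq3$, in all dimensions $1+n\geq3$, with sources and receivers in two different tubes.

Tzou \cite{Tzou} showed that one receiver can be enough. For the cubic wave equation on a three-dimensional Riemannian manifold, he recovered the ball of radius $T$ about a point $p$ from sources near $p$ and the signal recorded at $p$ for a time slightly longer than $2T$. Nursultanov, Oksanen and Tzou \cite{NOT} extended this to the conformal structure of globally hyperbolic manifolds of dimension $1+3$. An elliptic counterpart is in \cite{ST}.

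In \cite{Tzou,NOT} the solution is recorded along a whole timelike curve, and the sources must surround that curve throughout the experiment. In \cite{FLO} the tube of sources must continue until it leaves the chronological past of the last point of observation. The purpose of this paper is to remove all such conditions. The receiver will be a single \emph{event}, so that each source produces one number. The source region will be an arbitrary open set, which may be very small and lie far in the past.

Let $(M,g)$ be a smooth, connected, globally hyperbolic manifold of dimension $1+n$, $n\geq1$, and signature $(-,+,\dots,+)$. With $\Box_g=|g|^{-1/2}\partial_k|g|^{1/2}g^{kl}\partial_l$, we consider
\begin{equation}\label{eq}
Pu+N(u)=f,\qquad P=\Box_g+b+V,\qquad N(u)=\sum_{l=2}^m a_l(x)u^l .
\end{equation}
The vector field $b$ and the functions $V,a_l$ are smooth and real, $m\geq2$, and \emph{the leading coefficient $a:=a_m$ vanishes nowhere}. Fix an open set $W\subset M$ and a point $q\in M$. For small real $f\in C_c^\infty(W)$, equation \eqref{eq} has a unique solution $u_f$ near $J^-(q)$ which vanishes outside $J^+(\supp f)$, and $u_f$ depends smoothly on $f$ (see \cite{KLU,FLO}). Our data and the region to be recovered are
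\[
L(f):=u_f(q)\in\R,\qquad D:=I^+(W)\cap I^-(q).
\]
Here $J^\pm$ denote the causal, and $I^\pm$ the chronological, future and past.

Take two such equations, on $M_1$ and $M_2$. A \emph{gauge equivalence} between open sets $O_j\subset M_j$ is a triple $(\Psi,\lambda,c)$, where $\Psi:O_1\to O_2$ is a conformal diffeomorphism preserving the time orientation, $\lambda,c\in C^\infty(O_1;\R)$ vanish nowhere, and
\begin{equation}\label{gauge}
(P_2+N_2)\big(\Psi_*(\lambda u)\big)=\Psi_*\big(c\,(P_1+N_1)(u)\big),\qquad u\in C^\infty(O_1).
\end{equation}
We write $\Psi_*u=u\circ\Psi^{-1}$. Note that \eqref{gauge} forces $m_1=m_2$ and $\Psi^*g_2=(\lambda/c)g_1$.

Suppose that $W$ is identified, merely as a smooth manifold, with an open subset of each $M_j$. We write $L_1=L_2$ if for every real $f\in C_c^\infty(W)$ we have $L_1(\tau f)=L_2(\tau f)$ for all small $\tau\in\R$.

\begin{theorem}\label{main}
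Let $q_j\in M_j$, and assume that $D_1\neq\emptyset$. Then $L_1=L_2$ if and only if $W\cap D_1=W\cap D_2$ and there is a gauge equivalence $(\Psi,\lambda,c)$ from $D_1$ onto $D_2$ such that
\begin{equation}\label{normalization}
\Psi=\mathrm{id},\ c=1\ \text{ on }W\cap D_1,\qquad \Psi(x)\to q_2,\ \lambda(x)\to1\ \text{ as }x\to q_1.
\end{equation}
\end{theorem}

In particular, $L$ determines the topological, differential and conformal structure of $D$. Neither the position of $q$ nor the coefficients in $W$ are known beforehand, and there is no assumption on conjugate or cut points. Since the theorem is an equivalence, neither the region nor the gauge can be improved. For the model equation the gauge usually disappears.

\begin{corollary}\label{power}
Suppose that both equations are of the form $\Box_gu+u^m=f$ with $(m-1)(n-1)\neq4$. Then the map $\Psi$ of Theorem \ref{main} is an isometry.
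\end{corollary}

The three excluded cases are true exceptions, see Remark \ref{exception}. For product metrics there are no exceptions.

\begin{corollary}\label{riem}
Let $(X_j,\bar g_j)$ be complete connected Riemannian manifolds of dimension $n\geq2$ with a common nonempty open subset $U$. Let $p_j\in X_j$ and $T,\delta>0$, with $d_{\bar g_1}(p_1,U)<2T$. Consider equations \eqref{eq} on $(\R\times X_j,-dt^2+\bar g_j)$, with $W=(0,\delta)\times U$ and $q_j=(2T,p_j)$. If $L_1=L_2$, then there is a Riemannian isometry between the sets
\[
E_j=\{x\in X_j\mid d_{\bar g_j}(x,U)+d_{\bar g_j}(x,p_j)<2T\}
\]
which fixes $U\cap E_1$ pointwise and maps $p_1$ to $p_2$. If $p_1\in U$, it maps $B_{\bar g_1}(p_1,T)$ onto $B_{\bar g_2}(p_2,T)$.
\end{corollary}

For $n=m=3$ this gives the main theorem of \cite{Tzou}, using only the value of the signal at time $2T$ and sources which act for an arbitrarily short time.

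\begin{remark}
Some nonlinearity is necessary. For the linear wave equation in $\R^{1+3}$, Huygens' principle gives $L=0$ for every $q$ with $W\subset I^-(q)$. We do not treat the non-polynomial nonlinearities which \cite{LUW,CLZ} allow with more data. Our proof uses derivatives of $L$ of unbounded order and gives no stability estimate.
\end{remark}

The idea of the proof is to enlarge the set of sources for which the two experiments are known to agree, until it contains all sources in the diamond. Waves whose high frequencies add up to zero act, through the nonlinearity, like a new source which does not oscillate. This way of generating new forcing terms is familiar from the work of Agrachev and Sarychev \cite{AS} in control theory.

The obstacle is refocusing. Waves which cross at one point may cross again later, as they always do on $\R\times S^n$, and then the new source comes with unwanted copies. With a single event as receiver there is no arrival time by which to tell the copies apart. We therefore send all the waves along the \emph{same} null geodesic. This produces a source spread over the entire geodesic, with an explicit weight. Using that source to emit one of the waves in the next interaction has the effect of integrating the weight. By iteration we obtain enough weights to approximate any function of a strictly increasing parameter, and so to place a source near any chosen point of the geodesic. The same parameter tells us which point of the other manifold corresponds to it.

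Section \ref{prelim} makes precise what is meant by a new source. Section \ref{collinear} moves sources along null geodesics. Section \ref{recover} shows that the equations are gauge equivalent wherever they share sources, and completes the proofs.

\section{Preliminaries}\label{prelim}

\subsection{Basic Definitions}
We use the following facts about a globally hyperbolic manifold \cite[Chapter 14]{ONeill}. It is strongly causal, its causal relation is closed, and $I^-(q)$ is the interior of $J^-(q)$. For compact $K,K'$ the sets $J^\pm(K)$ are closed and $J^+(K)\cap J^-(K')$ is compact. No future-inextendible causal curve stays in a compact set.

\begin{lemma}\label{broken}
If $x\in I^-(x')$, then $x$ is joined to $x'$ by at most two consecutive future-directed null geodesic segments.
\end{lemma}
\begin{proof}
Any future-inextendible null geodesic from $x$ has a last point in $J^-(x')$. This point is not in $I^-(x')$, so it equals $x'$ or is joined to $x'$ by a null geodesic.
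\end{proof}

A \emph{source} is a smooth complex valued function supported in $J^+(K)$ for some compact $K$. On the space of sources $P$ has an inverse $G$, the retarded Green operator, and $\supp Gf\subset J^+(\supp f)$. If $M'$ is open and $J^-(M')=M'$, then $Gf|_{M'}$ depends only on $f|_{M'}$, and for fixed $K$ it does so continuously in $C^\infty(M')$. See \cite[Chapter 3]{BGP}.

Everything that we evaluate at $q$ depends only on the sources near $J^-(q)$. We therefore also accept sources which are defined only on a set $M'\supset J^-(q)$ as above, extending them by a cutoff when convenient. \emph{Convergence} of sources means convergence in $C^\infty(M')$, with $M'$ and $K$ fixed.

\subsection{Linearization}
Given sources $f_1,\dots,f_k$, let $\ff=\sum\tau_if_i$. We call $\ff$ the \emph{background}. The equation $\uu=G(\ff-N(\uu))$ has a unique solution which is a formal power series in $\tau_1,\dots,\tau_k$ without constant term. All statements about such series are understood coefficient by coefficient. Let $F(f_1,\dots,f_k)$ be the coefficient of $\tau_1\cdots\tau_k$ in $\uu(q)$, and let $F$ be zero on the empty list. For each $k$ this is a continuous symmetric multilinear form which commutes with complex conjugation. For real $f\in C_c^\infty(W)$,
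\begin{equation}\label{taylor}
F(f,\dots,f)=\partial_\tau^kL(\tau f)|_{\tau=0}.
\end{equation}

The linearized operator $P+N'(\uu)$ has the inverse
\begin{equation}\label{neumann}
G_\uu=\sum_{r\geq0}\big(-GN'(\uu)\big)^rG .
\end{equation}
Each coefficient is a finite sum, because $N'(\uu)$ has no constant term. Define a series $\zz$ of distributions supported in $J^-(q)$ by $\langle\zz,h\rangle=(G_\uu h)(q)$.

Let $h_1,\dots,h_l$ be further sources, and consider the formal solution with source $\ff+\sum t_ih_i$. For $\emptyset\neq I\subset\{1,\dots,l\}$, let $u_I$ be its mixed derivative in the variables $t_i$, $i\in I$, at $t=0$. Differentiating the equation gives $u_I=G_\uu R_I$, where $R_{\{i\}}=h_i$ and
\begin{equation}\label{faa}
R_I=-\sum_{r\geq2}\ \sum_{\{I_1,\dots,I_r\}}N^{(r)}(\uu)\,u_{I_1}\cdots u_{I_r},\qquad |I|\geq2 .
\end{equation}
The inner sum is over the partitions of $I$ into $r$ nonempty sets. Writing $R=R_{\{1,\dots,l\}}$, we have
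\begin{equation}\label{pairing}
\langle\zz,R\rangle=\sum_{r\geq0}\frac1{r!}F(h_1,\dots,h_l,\underbrace{\ff,\dots,\ff}_{r}).
\end{equation}

\subsection{Admissible Sources}\label{adm section}
We now regard two equations as one equation on $M=M_1\sqcup M_2$, so that a source is a pair of sources. Fix $\alpha_1,\alpha_2\in\R$ and set
\[
F=\alpha_1F_1+\alpha_2F_2,\qquad \zz=(\alpha_1\zz_1,\alpha_2\zz_2),\qquad J^-(q)=J^-(q_1)\sqcup J^-(q_2).
\]
Formulas \eqref{faa} and \eqref{pairing} remain valid. Fix also a linear space $\cS_0$ of sources, closed under conjugation, such that $F$ vanishes on all lists of elements of $\cS_0$.

Call a list $(f_1,\dots,f_k)$ of sources \emph{silent} if $F(f_1,\dots,f_k,h_1,\dots,h_l)=0$ for all $l\geq0$ and $h_i\in\cS_0$. The empty list is silent. Call a source $h$ \emph{admissible} if appending $h$ to any silent list gives a silent list. The elements of $\cS_0$ are admissible. It follows that
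\begin{equation}\label{criterion}
h\text{ is admissible}\iff F(h,f_1,\dots,f_k)=0\text{ for every silent list }(f_1,\dots,f_k).
\end{equation}

\begin{lemma}\label{adm}
i) The admissible sources form a linear space $\cS\supset\cS_0$, closed under conjugation and under limits. It contains the sources which vanish near $J^-(q)$, and $F$ vanishes on all lists of elements of $\cS$.

ii) Let $h_1,\dots,h_l$ be admissible sources which depend on $\epsilon>0$ and, continuously, on a parameter $\nu$ in a compact subset of a Euclidean space. Let $\varphi$ be a continuous function of $\nu$ and $h$ a source. If, for every background $\ff$,
\[
\epsilon^{-n}\int\varphi(\nu)R\,d\nu\to h\qquad\text{as }\epsilon\to0,
\]
then $h$ is admissible.
\end{lemma}
\begin{proof}
Part i) follows from \eqref{criterion}, since the conjugate of a silent list is silent and every list of admissible sources is silent. For ii), take a silent list $(f_1,\dots,f_k)$ and the background $\sum\tau_if_i$. Then $F(h_1,\dots,h_l,f_1,\dots,f_k)=0$. By \eqref{pairing} this number is the coefficient of $\tau_1\cdots\tau_k$ in $\langle\zz,R\rangle$. So the same coefficient of $\langle\zz,h\rangle$, which is $F(h,f_1,\dots,f_k)$, vanishes.
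\end{proof}

A \emph{matching} is a triple $(O,\Psi,c)$, where $O\subset M_1$ is open and nonempty, $\Psi$ is a diffeomorphism of $O$ onto an open subset of $M_2$, $c\in C^\infty(O;\mathbb C)$ vanishes nowhere, and
\[
\big(h,\Psi_*(ch)\big)\in\cS\qquad\text{for all }h\in C_c^\infty(O).
\]

\section{Analysis of Collinear Wave Interaction}\label{collinear}

We keep the setting of Section \ref{adm section}. This section is devoted to the following

\begin{proposition}\label{transport}
Let $(O,\Psi,c)$ be a matching such that $(\Psi,\lambda,c)$ is a gauge equivalence for some $\lambda$. Let $\gamma$ be a future-directed null geodesic of $M_1$ with $\gamma(0)\in O$, and let $x=\gamma(s_1)$, $s_1>0$. Then $x$ has a neighborhood $O'$ such that either $O'$ is the domain of a matching, or $(h,0)\in\cS$ for all $h\in C_c^\infty(O')$.
\end{proposition}

We first normalize. Shrink $O$ around $\gamma(0)$, and extend $\Psi_*\lambda$ and $\Psi_*c$ to nowhere vanishing functions $\lambda,c$ on $M_2$. Replace the second equation by $c^{-1}(P_2+N_2)(\lambda\,\cdot)$, each source $f$ on $M_2$ by $f/c$, and $\alpha_2$ by $\lambda(q_2)\alpha_2$. The new equation is again of the form \eqref{eq}, and the statement to be proved is unchanged. We may therefore regard $O$ as a common open subset of $M_1$ and $M_2$ on which the equations and time orientations coincide, with $(h,h)\in\cS$ for all $h\in C_c^\infty(O)$.

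\subsection{Wave Packets Along Null Geodesics}
Take a spacelike hypersurface through $\gamma(0)$. Parametrize the null directions based on it and close to $\dot\gamma(0)$ by a ball $\Gamma\subset\R^{2n-1}$ centered at $0$. Choose initial vectors in these directions smoothly, with $\dot\gamma(0)$ at $\nu=0$. For $\nu\in\Gamma$ we obtain null geodesics $\gamma^j_\nu$ in $M_j$, and $\gamma_0^1=\gamma$.

Choose $s_0\in(0,s_1)$ with $\gamma([-s_0,s_0])\subset O$. Choose $s_0<S_j'<S_j$ in the domain of $\gamma_0^j$, with $S_1'>s_1$, so that $\gamma_0^j([S_j',S_j])$ misses $J^-(q_j)$. Let
\[
\mathcal I=[-s_0,S_1]\sqcup[-s_0,S_2],\qquad \pi:\Gamma\times\mathcal I\to M,\quad\pi(\nu,s)=\gamma_\nu(s),
\]
where $\gamma_\nu$ stands for $\gamma_\nu^j$ on the $j$th interval. We shrink $\Gamma$ so that everything is smooth on a neighborhood of its closure. The map $\pi$ is a submersion, whether or not there are conjugate points. Indeed, the lifted geodesics foliate the $2n$-dimensional bundle of null directions and $\Gamma$ is transverse to them, so $\pi$ lifts to a local diffeomorphism into this bundle. We write $\pi_*w$ for the push-forward of the density $w\,d\nu\,ds$, divided by the volume density of $g$.

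We use Fermi coordinates, as in \cite{FO}. Complete $e_0=\dot\gamma_\nu$ to a parallel frame $e_0,\dots,e_n$ in which $g(e_0,e_1)=g(e_k,e_k)=1$ for $k\geq2$ and all other products vanish. Take it smooth in $\nu$ and the same on both manifolds at $s=0$. Set
\[
\pi^y(\nu,s)=\exp_{\gamma_\nu(s)}(y^1e_1+\dots+y^ne_n),\qquad|y|\leq\delta .
\]
For small $\delta$, each $\pi^y$ is a submersion, and for fixed $\nu$ the variables $(s,y)$ are coordinates on a tube around $\gamma_\nu$. In these coordinates
\begin{equation}\label{fermi}
g=2\,ds\,dy^1+\sum_{k\geq2}(dy^k)^2+O(|y|^2).
\end{equation}
Shrink $\Gamma$ and $\delta$ so that the parts of the tubes with $|s|\leq s_0$ lie in $O$, and the parts with $s\in[S_j',S_j]$ lie in a compact set $K'$ disjoint from $J^-(q)$. We work on
\[
M'=M\setminus J^+(K').
\]
This open set contains $J^-(q)$ and satisfies $J^-(M')=M'$. The far ends of the tubes are outside $M'$ and play no role.

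A \emph{profile} is a smooth map $(\nu,s)\mapsto A(\nu,s,\cdot)$ from $\Gamma\times\mathcal I$ to the Schwartz space $\mathscr S(\R^n_Y)$ which vanishes for $s\leq-s_0/2$. Fix $\chi\in C_c^\infty(\{|y|<\delta\})$ equal to $1$ near $0$. For $\kappa\in\R$ define, in the Fermi coordinates of $\gamma_\nu$,
\[
[A]_\kappa=\chi(y)\,e^{\ii\kappa y^1/\epsilon^2}A(\nu,s,y/\epsilon),
\]
and extend it by zero to a source on $M'$. A \emph{packet} of frequency $\kappa$ and leading profile $A_0$ is a family of sources $u=u_{\epsilon,\nu}$, continuous in $\nu$ and supported in a fixed $J^+(K)$, such that
\[
u\sim\sum_{r\geq0}\epsilon^r[A_r]_\kappa
\]
for some profiles $A_r$. This means that, for each seminorm of $C^\infty(M')$ and each $l$, all sufficiently long partial sums differ from $u$ by $O(\epsilon^l)$. Here and below $\nu$ ranges over an arbitrary compact subset of $\Gamma$, $\epsilon$ is small, and the estimates are uniform in $\nu$.

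Write $g^{-1}(dy^1,dy^1)=Qy\cdot y+O(|y|^3)$ with $Q(\nu,s)$ real and symmetric. Let $b_0=\frac12g(b,\dot\gamma_\nu)$ and $\varrho=\exp(-\int_0^sb_0)$. By \eqref{fermi} and Taylor's formula,
\begin{equation}\label{expand}
\epsilon^2P[A]_\kappa\sim[\cL_\kappa A]_\kappa+\sum_{r\geq1}\epsilon^r[\cL_{\kappa,r}A]_\kappa,\qquad
\cL_\kappa=2\ii\kappa(\partial_s+b_0)+\sum_{k\geq2}\partial_{Y^k}^2-\kappa^2QY\cdot Y .
\end{equation}
The $\cL_{\kappa,r}$ are differential operators in $(s,Y)$ whose coefficients are smooth in $(\nu,s)$ and polynomial in $Y$.

For $\kappa\neq0$, the operator $\varrho^{-1}\cL_\kappa\varrho$ is a Schr\"odinger operator with a real quadratic Hamiltonian. Its propagator is metaplectic, so it acts on $\mathscr S(\R^n)$ and depends smoothly on the parameters \cite[Chapter 3]{CR}. Hence for every profile $B$ there is a unique profile $A=\cL_\kappa^{-1}B$ with $\cL_\kappa A=B$, and $A$ is smooth in $\kappa\neq0$.

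\begin{lemma}\label{packets}
i) A product of packets is a packet. The frequencies add and the leading profiles multiply. Multiplying a packet by $\phi\in C^\infty(M)$ gives a packet whose leading profile is multiplied by $\phi\circ\pi$.

ii) If $h$ is a packet of frequency $\kappa\neq0$ and leading profile $B$, then, for every background, $\epsilon^{-2}G_\uu h$ is a packet of frequency $\kappa$ and leading profile $\cL_\kappa^{-1}B$.

iii) If $h$ is a packet of frequency $0$ and leading profile $B$, and $\varphi\in C_c^\infty(\Gamma)$, then
\[
\epsilon^{-n}\int\varphi(\nu)h_{\epsilon,\nu}\,d\nu\to\pi_*\Big(\varphi\int B\,dY\Big)\qquad\text{in }C^\infty(M').
\]
\end{lemma}
\begin{proof}
Part i) follows from Taylor's formula, since a change of the cutoff $\chi$ costs $O(\epsilon^\infty)$.

For ii), write $h\sim\sum\epsilon^r[B_r]_\kappa$ and solve successively $\cL_\kappa A_r=B_r-\sum_{i=1}^r\cL_{\kappa,i}A_{r-i}$. Let $\tilde u$ be a partial sum of $\sum\epsilon^r[A_r]_\kappa$. A derivative costs at most a factor $\epsilon^{-2}$. So by \eqref{expand}, $P\tilde u-\epsilon^{-2}h=O(\epsilon^l)$ in any given seminorm once the sum is long enough. The continuity of $G$ proves the claim for $G$. By this and i), the $r$th term of \eqref{neumann} contributes $\epsilon^{2r}$ times a packet.

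For iii), the substitution $y=\epsilon Y$ gives
\[
\epsilon^{-n}\int\varphi\,[B]_0\,d\nu=\int\chi(\epsilon Y)\,\pi_*^{\epsilon Y}\Big(\varphi\,B(\cdot,Y)\,|g|^{1/2}(\cdot,\epsilon Y)\Big)\,dY .
\]
Push-forward by the submersion $\pi^y$ preserves smoothness and depends smoothly on $y$. The integrand thus decays rapidly in $Y$ in each seminorm of $C^\infty(M')$, uniformly in $\epsilon$, and dominated convergence applies. The other terms of the expansion of $h$ contribute $O(\epsilon)$.
\end{proof}

We shall need the classical Gaussian beams. Let $C=\mathrm{diag}(0,1,\dots,1)$, and let the $n\times n$ matrices $E,Z$ solve
\[
\partial_sE=CZ,\qquad\partial_sZ=-QE,\qquad E(0)=\mathrm{Id},\quad Z(0)=\ii\,\mathrm{Id}.
\]
The identities $E^*Z-Z^*E=2\ii\,\mathrm{Id}$ and $E^TZ=Z^TE$ are preserved. Hence $E$ is invertible, and $H=ZE^{-1}$ is symmetric with $\operatorname{Im}H=(EE^*)^{-1}>0$. Put $\beta=(\det E)^{-1/2}$, with $\beta=1$ at $s=0$. Then $\partial_sH+HCH+Q=0$ and $2\partial_s\beta+\operatorname{tr}(CH)\beta=0$. So the functions
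\[
A^\kappa=\varrho\beta\,e^{\ii\kappa HY\cdot Y/2}\quad(\kappa>0),\qquad A^\kappa=\overline{A^{-\kappa}}\quad(\kappa<0)
\]
satisfy $\cL_\kappa A^\kappa=0$. Let $\eta_0(s)$ be smooth, equal to $0$ for $s\leq-s_0/2$ and to $1$ for $s\geq0$. The source
\begin{equation}\label{beam}
h^\kappa=\epsilon^{-2}[2\ii\kappa\,\eta_0'A^\kappa]_\kappa
\end{equation}
is supported in $O$ and is the same on both manifolds, so it is admissible. By Lemma \ref{packets}, $G_\uu h^\kappa$ is a packet with leading profile $\eta_0A^\kappa$.

\subsection{Interaction Producing Sources on Null Geodesics}
A \emph{weight} is a function $w\in C^\infty(\Gamma\times\mathcal I)$ which vanishes for $s\leq0$. We call it \emph{admissible} if $\pi_*(\varphi w)\in\cS$ for all $\varphi\in C_c^\infty(\Gamma)$. The admissible weights form a closed linear subspace of $C^\infty(\Gamma\times\mathcal I)$. It contains every weight which vanishes for $s\geq s_0$ and is the same on the two intervals. We call these weights \emph{local}.

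We first turn an admissible weight into an oscillating admissible source.

\begin{lemma}\label{superpose}
Let $w$ be an admissible weight vanishing near $s=S_j$, $j=1,2$. Let $\kappa\in\R$ and $\omega\in C_c^\infty(\R^{2n-1})$. There is a packet of admissible sources, of frequency $\kappa$, whose leading profile $B$ is smooth in $\kappa$ and satisfies
\begin{equation}\label{B}
\int B(\nu,s,Y)\phi(Y)\,dY=w(\nu,s)\int\omega(\zeta)\,e^{-\ii\kappa\Phi(\nu,s,\zeta)}\phi\big(\Theta(\nu,s)\zeta\big)\,d\zeta
\end{equation}
for all smooth $\phi$. The function $\Phi$ and the linear maps $\Theta(\nu,s):\R^{2n-1}\to\R^n$ are smooth and independent of $\omega$, and $\Phi(\nu,s,0)=0$.
\end{lemma}
\begin{proof}
Let $s(\nu,\nu',s')$ and $y(\nu,\nu',s')$ be the Fermi coordinates, relative to $\gamma_\nu$, of the point $\gamma_{\nu'}(s')$. At $\nu'=\nu$ they equal $s'$ and $0$, and $\partial_{\nu'}y^1=g(\partial_\nu\gamma_\nu,\dot\gamma_\nu)$ by \eqref{fermi}. The last expression does not depend on $s'$, because its derivative is $\frac12\partial_\nu\, g(\dot\gamma_\nu,\dot\gamma_\nu)=0$. Therefore, for $\nu'=\nu+\epsilon\zeta$,
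\[
y(\nu,\nu',s')=\epsilon Y_\epsilon(\nu,s',\zeta),\qquad y^1(\nu,\nu',s')-y^1(\nu,\nu',0)=\epsilon^2\Phi_\epsilon(\nu,s',\zeta),
\]
where $Y_\epsilon$ and $\Phi_\epsilon$ are smooth in all variables up to $\epsilon=0$ and vanish at $\zeta=0$. Moreover $Y_0=\Theta(\nu,s')\zeta$ is linear in $\zeta$, and $\Theta$ is surjective since $\pi$ is a submersion. Put $\Phi=\Phi_0$.

The function $y^1(\nu,\nu',0)$ is the same for both manifolds. Hence
\[
h_{\epsilon,\nu}=\pi_*(\varphi_{\epsilon,\nu}w),\qquad
\varphi_{\epsilon,\nu}(\nu')=\epsilon^{1-n}\,\omega\Big(\frac{\nu'-\nu}\epsilon\Big)e^{\ii\kappa y^1(\nu,\nu',0)/\epsilon^2},
\]
is admissible. We have $d\nu'=\epsilon^{2n-1}d\zeta$ and $dy=\epsilon^ndY$. It follows that $h_{\epsilon,\nu}=e^{\ii\kappa y^1/\epsilon^2}B_\epsilon(\nu,s,y/\epsilon)$, where $B_\epsilon|g|^{1/2}ds\,dY$ is the push-forward of the compactly supported density
\[
\omega(\zeta)\,e^{-\ii\kappa\Phi_\epsilon(\nu,s',\zeta)}\,w(\nu+\epsilon\zeta,s')\,ds'\,d\zeta
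\]
by the map $(s',\zeta)\mapsto(s,Y_\epsilon)$. At $\epsilon=0$ this map is the submersion $(s',\zeta)\mapsto(s',\Theta\zeta)$. So $B_\epsilon$ is smooth in $(\epsilon,\kappa,\nu,s,Y)$ up to $\epsilon=0$, with uniformly bounded support in $Y$. Its Taylor expansion in $\epsilon$ shows that $h$ is a packet, and $B=B_0$ satisfies \eqref{B}.
\end{proof}

In what follows we write $a$ also for $a\circ\pi$.

\begin{lemma}\label{volterra}
Let each of $\beta_1,\dots,\beta_{m-1}$ be either $\beta$ or $\bar\beta$. If $w$ is an admissible weight, then so is
\[
a\,\varrho^m\beta_2\cdots\beta_{m-1}\int_0^s\varrho^{-1}\beta_1w\,ds'.
\]
\end{lemma}
\begin{proof}
Admissibility of a weight depends only on its values for $s\leq S_j'$, so we may assume that $w$ vanishes near $s=S_j$. Let $0<t<1/2$. For $i<m$ set $\kappa_i=t^{i-1}$ if $\beta$ was chosen for $\beta_i$, and $\kappa_i=-t^{i-1}$ otherwise. Set $\kappa_m=-(\kappa_1+\dots+\kappa_{m-1})$. No nonempty subsum of $\kappa_1,\dots,\kappa_{m-1}$ vanishes. Hence $\kappa_I:=\sum_{i\in I}\kappa_i\neq0$ for every nonempty proper subset $I$ of $\{1,\dots,m\}$.

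For $i<m$ let $h_i=h^{\kappa_i}$ be the source \eqref{beam}. Let $h_m$ be $\epsilon^{-2}$ times the packet of Lemma \ref{superpose} with frequency $\kappa_m$, and let $A=\cL_{\kappa_m}^{-1}B$. Both $B$ and $A$ vanish for $s\leq0$.

Take any background. By Lemma \ref{packets}, the $u_{\{i\}}$ are packets, with leading profiles $\eta_0A^{\kappa_i}$ for $i<m$ and $A$ for $i=m$. By \eqref{faa} and induction, $u_I$ is $\epsilon^2$ times a packet of frequency $\kappa_I$ when $2\leq|I|<m$. So $R=R_{\{1,\dots,m\}}$ is a packet of frequency zero, and only the partition into singletons contributes to its leading profile. As $N^{(m)}(\uu)=m!\,a$, this profile is $-m!\,a\,A^{\kappa_1}\cdots A^{\kappa_{m-1}}A$. It does not depend on the background. By Lemma \ref{packets} iii) and Lemma \ref{adm} ii), the weight
\[
a\int A^{\kappa_1}\cdots A^{\kappa_{m-1}}A\,dY
\]
is admissible.

Now let $t\to0$. For $2\leq i<m$ we have $A^{\kappa_i}\to\varrho\beta_i$, together with all derivatives in $(\nu,s)$, and these derivatives are bounded by fixed polynomials in $Y$. The profile $A$ converges as well, since $\kappa_m\to-\kappa_1\neq0$. We obtain the admissible weight
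\begin{equation}\label{limit weight}
a\,\varrho^{m-2}\beta_2\cdots\beta_{m-1}\int A^{\kappa_1}A\,dY,\qquad\text{where now }\cL_{-\kappa_1}A=B .
\end{equation}
Integrating $A^{\kappa_1}\cL_{-\kappa_1}A-A\,\cL_{\kappa_1}A^{\kappa_1}$ over $Y$ gives
\[
-2\ii\kappa_1(\partial_s+2b_0)\int A^{\kappa_1}A\,dY=\int A^{\kappa_1}B\,dY .
\]
Finally let $\omega$ run through an approximate identity. By \eqref{B} the right side tends to $\varrho\beta_1w$ in $C^\infty$. Therefore
\[
\int A^{\kappa_1}A\,dY\to\frac{\ii}{2\kappa_1}\,\varrho^2\int_0^s\varrho^{-1}\beta_1w\,ds'
\]
in $C^\infty$, and the lemma follows from \eqref{limit weight}.
\end{proof}

\subsection{Localizing the New Sources}
Take $\beta_2,\dots,\beta_{m-1}$ to be $\beta,\bar\beta,\beta,\dots$ in turn, and define the nowhere vanishing functions
\[
\varpi=a\,\varrho^m\beta_2\cdots\beta_{m-1},\qquad\mu=\varrho^{-1}\bar\beta\,\varpi .
\]
If $m$ is odd, then $\mu$ is real. If $m$ is even, then $\varpi$ is real and $\bar\mu=\varrho^{-1}\beta\varpi$. In both cases Lemma \ref{volterra} shows that
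\begin{equation}\label{closure}
\varpi v\text{ admissible}\quad\Longrightarrow\quad\varpi\int_0^s\mu v\,ds'\ \text{ and }\ \varpi\int_0^s\bar\mu v\,ds'\ \text{ admissible}.
\end{equation}
Fix a smooth function $\eta(s)$ equal to $0$ for $s\leq0$ and to $1$ for $s\geq s_0$.

\begin{lemma}\label{clock}
There is a real $\sigma\in C^\infty(\Gamma\times\mathcal I)$, the same on the two intervals for $|s|\leq s_0$ and with $\partial_s\sigma>0$ for $s\geq0$, such that
\[
\pi_*\big(\varpi\eta\,\theta(\nu,\sigma)\big)\in\cS\qquad\text{for all }\theta\in C_c^\infty(\Gamma\times\R).
\]
\end{lemma}
\begin{proof}
Let $\mathcal A$ be the smallest linear space of functions on $\Gamma\times\mathcal I$ which contains $1$ and is preserved by $v\mapsto\int_0^s\mu v$ and $v\mapsto\int_0^s\bar\mu v$. It is spanned by iterated integrals in the sense of Chen \cite{Chen}. It is closed under conjugation. It is also closed under products, by the Leibniz rule and induction on the total number of integrations. Its elements are the same on the two intervals for $|s|\leq s_0$.

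We claim that $\varpi\eta v$ is admissible for $v\in\mathcal A$. For $v=1$, apply \eqref{closure} to the local weight $\varpi\eta'/\mu$. If the claim holds for $v$, and $\tilde v=\int_0^s\mu v$, then
\[
\eta\tilde v=\int_0^s\mu\,\big(\eta v+\eta'\tilde v/\mu\big)\,ds'
\]
and $\varpi\eta'\tilde v/\mu$ is local. So \eqref{closure} gives the claim for $\tilde v$, and likewise with $\bar\mu$. The claim extends to the closure $\overline{\mathcal A}$ in $C^\infty$, which is again an algebra.

It now suffices to find a real $\sigma\in\overline{\mathcal A}$ with $\partial_s\sigma>0$ for $s\geq0$. Indeed, every $\theta$ is a limit in $C^\infty$ of finite sums $\sum\varphi_r(\nu)\sigma^r$, with all $\varphi_r$ supported in one compact subset of $\Gamma$.

For odd $m$ we can take $\sigma=\pm\int_0^s\mu$. In general we adapt the hyperbolic development of paths used by Hambly and Lyons \cite{HL}. Choose a constant $\Lambda$ with $\Lambda|\mu|>|\partial_s\arg\mu|$ on $\Gamma\times\mathcal I$, and solve
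\[
\partial_s\xi=\Lambda\mu\bar\xi,\qquad\xi|_{s=0}=\xi_0,
\]
where $\xi_0=1$ if $a>0$ and $\xi_0=\ii$ if $a<0$. The Picard iterates lie in $\mathcal A$ and converge in $C^\infty$, so $\sigma:=|\xi|^2\in\overline{\mathcal A}$. The solution $\xi$ has no zeros. Since $\mu=a$ at $s=0$, we can choose the angle $\vartheta=\arg\mu-2\arg\xi$ to vanish there. We compute
\[
\partial_s\log|\xi|=\Lambda|\mu|\cos\vartheta,\qquad\partial_s\vartheta=\partial_s\arg\mu-2\Lambda|\mu|\sin\vartheta .
\]
By the choice of $\Lambda$, the second equation keeps $|\vartheta|<\pi/6$ for $s\geq0$. The first then gives $\partial_s\sigma>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transport}]
Write $\sigma_j$ for $\sigma$ on the $j$th interval and put $\sigma^*=\sigma_1(0,s_1)$. Then $\sigma^*>\sigma_1(0,s_0)=\sigma_2(0,s_0)$. We use Lemma \ref{clock} with $\theta$ supported close to $(0,\sigma^*)\in\R^{2n}$, so that only points with $s>s_0$ contribute.

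Suppose first that $\sigma^*\leq\sigma_2(0,S_2')$. On both intervals we can use $(\nu,\sigma)$ near $(0,\sigma^*)$ as coordinates in place of $(\nu,s)$. Then $\pi$ becomes a pair of submersions $\pi_j$ from one neighborhood of $(0,\sigma^*)$ to $M_j$, with $\pi_1(0,\sigma^*)=x$. Lemma \ref{clock} says that
\begin{equation}\label{pair}
\big(\pi_{1*}(k_1\theta),\pi_{2*}(k_2\theta)\big)\in\cS,
\end{equation}
where $k_j$ is the nowhere vanishing function $\varpi/\partial_s\sigma$ on the $j$th interval.

The kernels of $d\pi_1$ and $d\pi_2$ at $(0,\sigma^*)$ have the same dimension, so they have a common complement. Choose affine coordinates $(v,v')\in\R^{n+1}\times\R^{n-1}$ centered at $(0,\sigma^*)$ in which this complement is $\{v'=0\}$. For small $v'$, the maps $\pi_j(\cdot,v')$ are diffeomorphisms of a fixed small ball onto their images. Put $\iota_j=\pi_j(\cdot,0)$.

Take $\theta=\theta_1(v)\theta_2(v')$ and let $\theta_2$ run through an approximate identity. (This step is void if $n=1$.) The sources \eqref{pair} converge in $C^\infty$ to
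\[
\big((\tilde k_1\theta_1)\circ\iota_1^{-1},\ (\tilde k_2\theta_1)\circ\iota_2^{-1}\big),
\]
where $\tilde k_j$ is $k_j(\cdot,0)$ times a positive Jacobian factor. As $\theta_1$ is an arbitrary test function on the ball, $\iota_2\circ\iota_1^{-1}$ and $(\tilde k_2/\tilde k_1)\circ\iota_1^{-1}$ define a matching near $x$.

If instead $\sigma^*>\sigma_2(0,S_2')$, then the second component of the source in Lemma \ref{clock} vanishes on $M'$. The same construction on $M_1$ alone gives $(h,0)\in\cS$ for all $h$ supported near $x$.
\end{proof}

\section{Recovering Geometric Data}\label{recover}

\subsection{Open Sets Are Visible From the Receiver}
Our first use of Proposition \ref{transport} concerns a single equation. It replaces unique continuation.

\begin{lemma}\label{visible}
If $O\subset I^-(q_1)$ is open and nonempty, then $F_1$ does not vanish on all lists of elements of $C_c^\infty(O)$.
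\end{lemma}
\begin{proof}
Call an open set $O\subset M_1$ blind if $F_1$ vanishes on all such lists. Given a nonempty blind set $O$, use the setting of Section \ref{adm section} with two copies of the first equation, $(\alpha_1,\alpha_2)=(1,0)$ and $\cS_0=\{(h,h)\mid h\in C_c^\infty(O)\}$. Proposition \ref{transport} applies to $(O,\mathrm{id},1)$, and in either alternative $O'$ is blind. So every point on a future-directed null geodesic from a blind set has a blind neighborhood. If the lemma failed, Lemma \ref{broken} would give a blind neighborhood of $q_1$. This is impossible, because $F_1(P_1\phi)=\phi(q_1)$ for all $\phi\in C_c^\infty(M_1)$.
\end{proof}

\subsection{Determining the Equation Locally}
From now on, unless stated otherwise, we assume that $L_1=L_2$ and take
\[
F=F_1-F_2,\qquad\cS_0=\{(f,f)\mid f\in C_c^\infty(W)\}.
\]
By \eqref{taylor} and polarization, $F$ vanishes on all lists of elements of $\cS_0$.

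\begin{proposition}\label{local}
Let $(O,\Psi,c)$ be a matching with $O\subset I^-(q_1)$. Then $\Psi(O)\subset I^-(q_2)$, and there is $\lambda$ such that $(\Psi,\lambda,c)$ is a gauge equivalence. For every background $\tau f$ with $f\in\cS$,
\begin{equation}\label{same solution}
\uu_2\circ\Psi=\lambda\uu_1\quad\text{on }O .
\end{equation}
\end{proposition}
\begin{proof}
We identify $O$ with $\Psi(O)$ and use only backgrounds $\tau f$ with $f\in\cS$. By \eqref{pairing}, $\langle\zz,R\rangle=0$ whenever $h_1,\dots,h_l\in\cS$. For $l=1$ this says that
\begin{equation}\label{same z}
\langle\zz_1,h\rangle=\langle\zz_2,ch\rangle,\qquad h\in C_c^\infty(O).
\end{equation}

\emph{Step 1: cancelling $\zz_1$.} There is no nonempty open $O'\subset O$ on which $\zz_1$ vanishes for all $f$. Otherwise $f=(h,ch)$ would give $F_1(h,\dots,h)=0$ for all $h\in C_c^\infty(O')$, contrary to Lemma \ref{visible}. Since $\zz_2$ is supported in $J^-(q_2)$, \eqref{same z} shows that the open set $\Psi(O)$ lies in $J^-(q_2)$, and hence in $I^-(q_2)$.

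Next let $O'\subset O$ be open, and let $\mathbf e=\sum_{r\geq0}\tau^re_r(f)$, where $e_r:\cS\to C^\infty(O')$ is a homogeneous polynomial of degree $r$. We claim that
\begin{equation}\label{cancel}
\mathbf e\,\zz_1=0\text{ on }O'\text{ for all }f\quad\Longrightarrow\quad\mathbf e=0 .
\end{equation}
If not, take the least $r$ with $e_r\neq0$. Choose $f$ and a nonempty open $O''\Subset O'$ such that $e_r(f)$ has no zeros on $\overline{O''}$. Write $\zz_1=\sum\tau^kz_k(f)$, and take the least $k$ for which the polynomial $z_k$ is not identically zero on $O''$. Then $e_rz_k=0$ on $O''$ identically on $\cS$. For any $f'\in\cS$ we get $z_k(f+tf')=0$ on $O''$ for small $t$. The coefficient of $t^k$ gives $z_k(f')=0$ on $O''$, a contradiction.

As $\cS$ is closed under conjugation, \eqref{same z} also holds with $\bar c$. Thus $(c-\bar c)\zz_1=0$, and $c$ is real by \eqref{cancel}.

\emph{Step 2: the principal part.} We use interactions with noncharacteristic frequencies, for which $G$ acts locally; compare the calculus of \cite{LLPT}. Let $\psi$ be a real function on an open set $O'\subset O$ such that $\Xi_j:=g_j^{-1}(d\psi,d\psi)$ has no zeros for $j=1,2$. Let $\kappa\neq0$, and let $B_\epsilon\sim\sum\epsilon^rB_r$ be supported in a fixed compact subset of $O'$. Solving order by order, dividing by $-\kappa^2\Xi_j$ at each step, we find on $M_j$
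\begin{equation}\label{elliptic}
G_\uu\big(e^{\ii\kappa\psi/\epsilon}B_\epsilon\big)=\epsilon^2e^{\ii\kappa\psi/\epsilon}A_\epsilon+O(\epsilon^\infty),\qquad A_0=-\frac{B_0}{\kappa^2\Xi_j}.
\end{equation}
Here $A_\epsilon\sim\sum\epsilon^rA_r$ is supported in the same compact set, and the remainder is estimated in $C^\infty(M_j)$.

Let $l\geq2$ and $(\kappa_1,\dots,\kappa_l)=(1,\dots,1,1-l)$. The sum of these numbers is zero, but no nonempty proper subsum is. Given $\phi\in C_c^\infty(O')$, write it as $\phi_1\cdots\phi_l$ with $\phi_i\in C_c^\infty(O')$, and use the admissible sources
\begin{equation}\label{elliptic sources}
h_i=\epsilon^{-2}e^{\ii\kappa_i\psi/\epsilon}(\phi_i,c\phi_i).
\end{equation}
By \eqref{faa} and \eqref{elliptic}, the amplitude of $u_I$ is $O(\epsilon^2)$ for $2\leq|I|<l$. So $R$ converges to a nonzero constant times
\[
\big(\phi\,\Xi_1^{-l}N_1^{(l)}(\uu_1),\ \phi\,c^l\,\Xi_2^{-l}N_2^{(l)}(\uu_2)\big).
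\]
From $\langle\zz,R\rangle=0$, \eqref{same z} and \eqref{cancel} we obtain
\begin{equation}\label{derivatives}
c\,N_1^{(l)}(\uu_1)=(c\,\Xi_1/\Xi_2)^l\,N_2^{(l)}(\uu_2),\qquad l\geq2 .
\end{equation}
Taking $l=\max(m_1,m_2)$ shows that the two degrees are equal, say to $m$, and that $(\Xi_1/\Xi_2)^m$ does not depend on $\psi$. At a given point, $d\psi$ can be any covector outside the two null cones. A quotient of quadratic forms which takes finitely many values is constant. Hence $c\,g_1^{-1}=\lambda g_2^{-1}$ for a smooth, real, nowhere vanishing function $\lambda$ on $O$.

For the rest of the proof we replace, on $O$, the second equation by $c^{-1}(P_2+N_2)(\lambda\,\cdot)$, its sources $h$ by $h/c$, and $\uu_2$ by $\uu_2/\lambda$. In this notation $P_1$ and $P_2$ have the same principal part, $\Xi_1=\Xi_2=:\Xi$, and \eqref{same z} and \eqref{derivatives} read
\[
\zz_1=\zz_2,\qquad N_1^{(l)}(\uu_1)=N_2^{(l)}(\uu_2),\quad l\geq2 .
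\]
In particular, $N_1$ and $N_2$ have the same leading coefficient $a$.

\emph{Step 3: the solutions agree.} If $m\geq3$, take $l=m-1$. Then $m!\,a(\uu_1-\uu_2)$ is independent of $\tau$, so $\uu_1=\uu_2$.

If $m=2$, write $P_2-P_1=b'+V'$ with a vector field $b'$ and a function $V'$. Use \eqref{elliptic sources} with $l=3$, so that $(\kappa_1,\kappa_2,\kappa_3)=(1,1,-2)$. Then
\[
R=-2a\sum_{r=1}^3u_{\{i,k\}}u_{\{r\}},\qquad\{i,k,r\}=\{1,2,3\}.
\]
By \eqref{elliptic}, the $r$th term has the leading part $\epsilon^2a^2\phi\,\Xi^{-4}\kappa_r^{-2}$ on both manifolds. Zeroth order coefficients, including $N'(\uu)$, affect $A_\epsilon$ in \eqref{elliptic} only by $O(\epsilon^2)$. Thus passing from the first equation to the second multiplies $A_\epsilon$ by
\[
1+\frac{\ii\epsilon\,b'(\psi)}{\kappa\,\Xi},
\]
up to an error $O(\epsilon^2)$. The $r$th term of $R$ involves four applications of \eqref{elliptic}, with frequencies $\kappa_i,\kappa_k,\kappa_r$ and $-\kappa_r$. Since $\sum_r\kappa_r^{-2}(\kappa_i^{-1}+\kappa_k^{-1})=3/2$, the two components of $R$ differ by
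\[
\tfrac32\,\ii\epsilon^3a^2\phi\,\Xi^{-5}\,b'(\psi)+O(\epsilon^4).
\]
It follows that $b'(\psi)\zz_1=0$. By \eqref{cancel} and the freedom in $\psi$, we get $b'=0$. Next, for $\phi\in C_c^\infty(O)$ we have $\langle\zz_j,(P_j+2a\uu_j)\phi\rangle=0$, because $q_j\notin O$. Subtracting these identities and using \eqref{cancel} gives $V'+2a(\uu_2-\uu_1)=0$. Hence again $\uu_1=\uu_2$. This proves \eqref{same solution}.

\emph{Step 4: the equations agree.} Take $f=(P_1\phi,P_1\phi)$ with $\phi\in C_c^\infty(O)$. Then $\uu_1=\tau\phi+O(\tau^2)$, and by Step 3,
\[
(P_2+N_2)(\uu_1)=(P_1+N_1)(\uu_1)\quad\text{on }O .
\]
The coefficient of $\tau$ gives $P_1=P_2$. The coefficients of $\tau^2,\dots,\tau^m$ then give $N_1=N_2$, one degree at a time. This is \eqref{gauge}.

It remains to compare the future cones. Let $x\in O$, and let $x'$ be the end point of a future-directed null $g_1$-geodesic segment in $O$ starting at $x$. The beam \eqref{beam} provides sources $h$, supported arbitrarily close to $x$, with $G_1h(x')\neq0$. By Step 3, the linear wave generated by $h$ in $M_2$ is also nonzero at $x'$. As the causal relation is closed, $x'$ lies in the causal future of $x$ in $M_2$. By strong causality, every future null vector of $g_1$ at $x$ is therefore future causal for $g_2$. The same holds with the metrics interchanged. Taking convex hulls, the future cones coincide. So $\lambda/c>0$, and $\Psi$ is conformal and preserves the time orientation.
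\end{proof}

\begin{lemma}\label{consistent}
Two matchings with domains in $I^-(q_1)$ agree on the intersection of their domains, and so do the associated functions $\lambda$.
\end{lemma}
\begin{proof}
Let the matchings be $(O,\Psi,c)$ and $(O',\Psi',c')$, and let $x\in O\cap O'$. Take $\phi\in C_c^\infty(O)$ with $\phi(x)=1$. By \eqref{gauge}, the admissible source $(P_1\phi,\Psi_*(cP_1\phi))$ generates the linear waves $\phi$ and $\Psi_*(\lambda\phi)$. By \eqref{same solution} for the second matching, $\Psi_*(\lambda\phi)$ takes the value $\lambda'(x)\neq0$ at $\Psi'(x)$. Shrinking the support of $\phi$ gives $\Psi'(x)=\Psi(x)$, and then $\lambda'(x)=\lambda(x)$. Finally $c=c'$ by \eqref{gauge}.
\end{proof}

\subsection{Determining the Causal Diamond}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $L_1=L_2$. Since $W\subset I^+(W)$, we have $W\cap D_1=W\cap I^-(q_1)$. This set is nonempty, and $(W\cap D_1,\mathrm{id},1)$ is a matching.

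Let $x\in D_1$. By Lemma \ref{broken}, it is reached from $W$ by at most two null segments, and these lie in $I^-(q_1)$. On each segment in turn we apply Proposition \ref{local} and then Proposition \ref{transport}, taking $O'\subset I^-(q_1)$. The second alternative of Proposition \ref{transport} is excluded by Lemma \ref{visible}. So $x$ lies in the domain of a matching contained in $I^-(q_1)$.

By Lemma \ref{consistent}, these matchings fit together to give a map $\Psi:D_1\to I^-(q_2)$ and functions $\lambda,c$. Locally they form gauge equivalences, and $\Psi=\mathrm{id}$, $c=1$ on $W\cap D_1$. Every point of $D_1$ is reached from $W\cap D_1$ by a future-directed timelike curve in $D_1$. Hence $\Psi(D_1)\subset D_2$.

Interchanging the two equations does not change $\cS$ and gives a map $\Psi':D_2\to D_1$. The inverse of a matching is a matching in the opposite direction. By Lemma \ref{consistent}, $\Psi'$ is therefore the inverse of $\Psi$. In particular $W\cap D_1=W\cap D_2$, and $(\Psi,\lambda,c)$ is a gauge equivalence from $D_1$ onto $D_2$.

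Let $x_k\in D_1$ tend to $q_1$, and let $x'\in D_2$. For large $k$ there is a future-directed timelike curve from $\Psi^{-1}(x')$ to $x_k$, and it stays in $D_1$. So $\Psi(x_k)\in I^+(x')\cap I^-(q_2)$. Since $x'$ can be taken arbitrarily close to $q_2$, strong causality gives $\Psi(x_k)\to q_2$. By Lemma \ref{visible} there is $f\in\cS_0$ for which $\uu_1(q_1)=\uu_2(q_2)$ is a nonzero series. Applying \eqref{same solution} to one of its nonzero coefficients gives $\lambda(x_k)\to1$. This proves \eqref{normalization}.

Conversely, suppose that a gauge equivalence as in the theorem exists. Let $u_1,u_2$ be the solutions for a small real $f\in C_c^\infty(W)$. By \eqref{gauge} and \eqref{normalization}, $\Psi_*(\lambda u_1)$ solves the second equation in $D_2$ with source $f$. It vanishes outside $J^+(\supp f)$, because causal curves from $\supp f$ to points of $D_1$ stay in $D_1$. Its extension by zero is thus a solution in $I^-(q_2)$, and by uniqueness it equals $u_2$. Letting $x\to q_1$ in $u_2(\Psi(x))=\lambda(x)u_1(x)$ gives $L_2(f)=L_1(f)$.
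\end{proof}

\subsection{Recovering the Metric From the Conformal Structure}
We use below that every component of $D_1$ meets $W$.

\begin{proof}[Proof of Corollary \ref{power}]
The nonlinear terms in \eqref{gauge} give $c=\lambda^m$. On $W\cap D_1$ we have $c=1$ and $\lambda/c>0$, so $\lambda=1$ there, and $\lambda>0$ on $D_1$. Thus $\Psi^*g_2=\Omega^2g_1$ with $\Omega=\lambda^{(1-m)/2}$. Now
\[
\Box_{\Omega^2g_1}(\lambda u)=\Omega^{-2}\lambda\Big(\Box_{g_1}u+g_1^{-1}\big(d\log(\lambda^2\Omega^{n-1}),du\big)\Big)+u\,\Box_{\Omega^2g_1}\lambda .
\]
By \eqref{gauge} the first order term vanishes. So $\lambda^2\Omega^{n-1}=\lambda^{2-(m-1)(n-1)/2}$ is locally constant, and hence equal to $1$. As the exponent is not zero, $\lambda=\Omega=1$.
\end{proof}

\begin{remark}\label{exception}
Let $(m-1)(n-1)=4$, that is, $(n,m)=(2,5)$, $(3,3)$ or $(5,2)$. Let $g_1$ be the Minkowski metric, $W$ a small neighborhood of the origin, and $q=(1,0)$. Take a nonzero, nonnegative $\phi\in C_c^\infty((1/3,2/3))$, and set
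\[
\lambda^{-1}=1+\phi(t-x^1),\qquad g_2=\Omega^2g_1,\qquad\Omega=\lambda^{(1-m)/2}.
\]
In the formula above the first order term vanishes. Taking $u=\lambda^{-1}$, which solves $\Box_{g_1}u=0$, shows that the zeroth order term vanishes too. So $(\mathrm{id},\lambda,\lambda^m)$ is a gauge equivalence satisfying \eqref{normalization}, and the data agree. However, the Ricci tensor of $g_2$ is $(n-1)\Omega\,\nabla^2(\Omega^{-1})$, so $g_2$ is not flat in $D$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{riem}]
The product metrics are globally hyperbolic by completeness, and
\[
D_j=\{(t,x)\mid d_{\bar g_j}(x,U)<t<2T-d_{\bar g_j}(x,p_j)\}.
\]
This set projects onto $E_j$, the fibers are intervals, and $D_1\neq\emptyset$. Let $\Psi$ be given by Theorem \ref{main}. The vector fields $\partial_t$ and $\Psi^*\partial_t$ are conformal Killing fields on $D_1$ which agree on $W\cap D_1$. In dimension at least three, a conformal Killing field on a connected manifold is determined by its $2$-jet at one point. Hence $\Psi^*\partial_t=\partial_t$.

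Since $\partial_t$ has unit length for both metrics, the conformal map $\Psi$ is an isometry. It follows that $\Psi^*dt=dt$, and so $t\circ\Psi=t$. Therefore $\Psi(t,x)=(t,\psi(x))$ for a local isometry $\psi:E_1\to E_2$. The same argument applies to $\Psi^{-1}$, so $\psi$ is bijective. By \eqref{normalization}, $\psi$ fixes $U\cap E_1$ pointwise, and letting $t\to2T$ in $\Psi(t,p_1)$ gives $\psi(p_1)=p_2$.

If $p_1\in U$, then $p_2=p_1$ and $B_{\bar g_j}(p_j,T)\subset E_j$. Both $\psi$ and $\psi^{-1}$ preserve the lengths of the minimizing geodesics issuing from the center, so they map the two balls into each other.
\end{proof}

\end{document}
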